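\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\setR}{\mathbb{R}}
\newcommand{\Rr}{\overset{\circ}{R}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\pr}{pr}

\title[Einstein metrics with boundaries of higher corank]{Einstein metrics on the ball with boundary distributions of higher corank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

The real, complex, quaternionic and octonionic hyperbolic spaces are complete Einstein metrics on a ball. They induce on the sphere at infinity a distribution of corank $0$, $1$, $3$ or $7$, the last case occurring only on $S^{15}$. Graham and Lee \cite{GL} and Biquard \cite{Biq} deformed these metrics while keeping the symmetric model at infinity. Armstrong and Biquard \cite{AB} then found that in corank $3$ (from dimension $11$ on) and in corank $7$, every small deformation of the distribution bounds an Einstein metric. The model at infinity becomes one of Heber's homogeneous Einstein metrics \cite{Heb}, and it changes with the boundary point.

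Heber's metrics exist for every corank, so it is natural to ask which distributions bound Einstein metrics once the division algebras are left behind. The method of \cite{AB} does not apply, because it starts from a hyperbolic metric in the interior. The other constructions in this area concern different boundaries: complex domains \cite{CY}, products of rank one spaces \cite{BM}, or cohomogeneity one deformations of solvmanifolds with noncompact orbits \cite{Tho}. To our knowledge, no Einstein metric on a ball was known with a boundary distribution of corank $q\geq4$, apart from those on $B^{16}$. We show that in large dimension the only obstruction to their existence is topological.

Let $\cD=\ker\theta$ be a distribution of rank $p$ and corank $q$ on the boundary of a compact manifold $M$. It is \emph{framed} if the quotient bundle is trivialised, so that $\theta=(\theta_1,\dots,\theta_q)$. Its Levi bracket is $\omega=\frac12d\theta|_\cD$. A pair of metrics $\gamma$ on $\cD$ and $\eta$ on the quotient is \emph{balanced} if, in orthonormal bases,
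\begin{equation}\label{eq:bal}
 \sum_a\omega_a^T\omega_a=q\,\mathrm{Id},\qquad \Tr(\omega_a^T\omega_b)=p\,\delta_{ab}.
\end{equation}
These are the Einstein equations for the solvable group attached to $\omega$. We say that $\cD$ is the \emph{boundary at infinity} of a metric $g$ on the interior of $M$ if
\begin{equation}\label{eq:asy}
 g=\frac{du^2}{4u^2}+\frac{\eta(\theta,\theta)}{u^2}+\frac\gamma u+O(\sqrt u).
\end{equation}
Here $u$ is a defining function, $(\gamma,\eta)$ is a smooth balanced pair, the data are extended smoothly inside, and the error is measured with $g$. Up to a constant factor, this is the asymptotic behaviour of \cite{AB}. In particular, $g$ is asymptotic at each boundary point to the Heber metric of the Levi bracket at that point.

\begin{theo}\label{th:ball}
For each $q\geq4$ there is $n_0(q)$ with the following property. If $n\geq n_0(q)$, every framed distribution of corank $q$ on $S^n$ is homotopic to a distribution $\cD$ which is the boundary at infinity of a complete Einstein metric on the ball $B^{n+1}$. All the $C^\infty$-small deformations of $\cD$ are also boundaries at infinity of complete Einstein metrics on the ball.
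\end{theo}

Let $a_q$ be the least dimension of a real vector space with $q$ anticommuting complex structures. Thus $a_1,\dots,a_8=2,4,4,8,8,8,8,16$ and $a_{q+8}=16a_q$.

\begin{coro}\label{co:adams}
Let $q\geq1$, $q\neq2$, and let $n$ be large in terms of $q$. The following are equivalent:
\begin{enumerate}
\item $B^{n+1}$ has a complete Einstein metric whose boundary at infinity is a distribution of corank $q$;
\item $S^n$ has a distribution of corank $q$;
\item $a_q$ divides $n+1$.
\end{enumerate}
\end{coro}

The equivalence of (2) and (3) is Adams' theorem \cite{Ada}, combined with \cite[\S27]{Ste}. Then (1) comes from Theorem \ref{th:ball} if $q\geq4$, and from the hyperbolic spaces if $q=1$ or $3$. Corank $2$ is a true exception, as we check at the end of Section \ref{sec:alg}.

The construction is not tied to the ball. After adding dimensions, one can prescribe any topology and a generic distribution.

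\begin{theo}\label{th:gen}
Let $q\geq4$, and let $B$ be a compact manifold of dimension at least $k_0(q)$, with possibly empty boundary. There is a $C^\infty$-dense set of framed distributions $\cD_B$ of corank $q$ on $\partial B$ with the following property. For every large enough multiple $N$ of $a_q$, the manifold $\partial(B\times D^N)$, with corners rounded, has a framed distribution $\cD$ of corank $q$ whose trace on $\partial B\times\{0\}$ is $\cD_B$, and such that $\cD$ and all its small deformations are boundaries at infinity of complete Einstein metrics on the interior of $B\times D^N$.
\end{theo}

Our bounds on the dimension are not explicit, and we make no claim about uniqueness or about the sign of the sectional curvature.

Since there is no Einstein metric to deform, we use the dimension as a large parameter. This idea is familiar, as a formal expansion, in the physics of black holes \cite{EST}. We consider boundaries with an action of $O(m)$, and find that the limit of the Einstein equation as $m\to\infty$ can be solved in closed form. The solution, formula (\ref{eq:G}), is a nonlinear analogue of the hemisphere model of hyperbolic space.

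The proof has three parts. The first is algebraic, and produces distributions on which (\ref{eq:bal}) can be solved at every point. The second constructs the limit metric and estimates its curvature as $m$ grows. The third corrects it to an Einstein metric, by a perturbation argument whose smallness condition does not involve the dimension.

\section{Expanding brackets}\label{sec:alg}

A \emph{bracket} on a real vector space $E$ is an element $\omega\in\Lambda^2E^*\otimes\setR^q$, that is, a family of skew maps $\omega_a:E\to E^*$. For a subspace $U\subset E$ we put $\omega U=\sum_a\omega_aU$, and we call $U$ isotropic if $\omega|_U=0$. The bracket is \emph{nonsingular} if $\sum z_a\omega_a$ is invertible for all $z\neq0$. It is \emph{expanding} if
$$\dim\omega U>\dim U\quad\text{for every isotropic }U\neq0 .$$
If $E=E_1\oplus E_2$ is a direct sum of brackets, then
\begin{equation}\label{eq:filt}
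 \dim\omega U\geq\dim\omega(U\cap E_1)+\dim\omega(\pr_2U).
\end{equation}

Fix anticommuting orthogonal complex structures $c_1,\dots,c_q$ on $\setR^{a_q}$. Their multiples define the \emph{Clifford bracket} $c$ on $\setR^N$ whenever $a_q$ divides $N$. A bracket $J$ on $\setR^N$ is \emph{nearly Clifford} if $\|J_a-c_a\|<q^{-1/2}$ in operator norm for all $a$. Such brackets are nonsingular, form a convex set, and are stable under direct sums.

A \emph{base} is a triple $(B,\varphi,\beta)$. Here $B$ is a compact manifold, $\varphi$ is a defining function for $\partial B$ which is positive inside, and $\beta$ is an $\setR^q$-valued $1$-form such that $d\varphi,\beta_1,\dots,\beta_q$ are independent along $\partial B$. Given a Euclidean space $F$ with a nonsingular bracket $J$, put
\begin{equation}\label{eq:thick}
 u=\varphi(b)-|X|^2,\qquad \theta=\beta+J(X,dX)
\end{equation}
on $B\times F$, and let $B_F=\{u\geq0\}$. Then $(B_F,u,\theta)$ is again a base, because for $X\neq0$ the forms $J_aX$ are independent and vanish on $X$. The manifold $B_F$ is the product of $B$ with a disc, with corners rounded. The Levi bracket of the distribution $\cD=\ker(du,\theta)$ on $\partial B_F$ is the restriction of $\frac12d\beta\oplus J$.

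The aim of this section is the following result.

\begin{prop}\label{pr:exp}
Let $q\geq4$, and let $(B,\varphi,\beta)$ be a base of dimension $k\geq k_0(q)$, with $\varphi$ a Morse function. For all large multiples $\nu$ of $a_q$, there are nearly Clifford expanding brackets on the spaces $V_\nu=\setR^\nu$ such that, after an arbitrarily small perturbation of $\beta$, the following holds. For every finite direct sum $F$ of the $V_\nu$, with any Euclidean norm, the Levi bracket of $\partial B_F$ is expanding at every point.
\end{prop}

We treat the two factors separately first.

\begin{lemm}\label{le:fibre}
Let $q\geq4$. There is $\sigma\in(0,1)$ such that, for any $\ell$, one can choose nearly Clifford brackets on $V_\nu$, for all large multiples $\nu$ of $a_q$, so that every finite direct sum $(F,J)$ of them satisfies
\begin{align}
 \dim JU&\geq(q-1)\dim U&&\text{if }\dim U\leq\ell,\label{eq:small}\\
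 \dim JU&\geq\sigma^{-1}\dim U&&\text{if $U$ is isotropic.}\label{eq:large}
\end{align}
\end{lemm}

\begin{proof}
The argument for (\ref{eq:large}) imitates Hoffman's eigenvalue bound for independent sets in graphs.

Anticommuting complex structures induce the same orientation. The $q$-tuples of orthogonal complex structures on $\setR^{a_q}$ with the orientation of the $c_a$ form a connected analytic manifold. Those which anticommute with a common nonzero endomorphism form an analytic subset. This subset is proper, since it does not contain the tuples beginning with $c_1,c_2,c_1c_2$. Choose $(I_a)$ outside it, with $\|I_a-c_a\|<\frac12q^{-1/2}$.

The operator $T_I(A)=\frac1q\sum I_aAI_a^T$ on endomorphisms is an average of orthogonal involutions, and $-1$ is not an eigenvalue. So its spectrum lies in $[-\sigma_0,1]$ with $0<\sigma_0<1$. The spectrum is the same for every multiple of $I$, and the inequality $(1-T_I)(T_I+\sigma_0)\geq0$ reads
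$$|T_IA|^2\leq\sigma_0|A|^2+(1-\sigma_0)\langle A,T_IA\rangle .$$
If $J$ is $\epsilon$-close in operator norm to a multiple of $I$, then $T_J$ satisfies the same inequality up to $C\epsilon|A|^2$, with $C$ absolute.

Apply this to the orthogonal projection $\Pi$ on a $J$-isotropic subspace $U\neq0$. We have $\langle\Pi,T_J\Pi\rangle=0$. The matrix $T_J\Pi$ is nonnegative, its image is $JU$, and its trace is at least $(1-\epsilon)^2\dim U$. Hence
$$\dim JU\geq\frac{(\Tr T_J\Pi)^2}{|T_J\Pi|^2}\geq\frac{(1-\epsilon)^4}{\sigma_0+C\epsilon}\dim U .$$
For a fixed small $\epsilon$, this gives (\ref{eq:large}) for all such $J$, a class which is stable under direct sums.

It remains to see that (\ref{eq:small}) holds for a generic bracket on $\setR^\nu$; it then passes to direct sums by (\ref{eq:filt}). If it fails for $U$ of dimension $j\leq\ell$, then $J(U,Z)=0$ for some $Z$ of codimension $(q-1)j-1$. The pairs $(U,Z)$ depend on at most $(qj-1)\nu$ parameters, and each pair imposes at least $qj(\nu-qj)$ independent linear conditions on $J$. For large $\nu$ the second number is the larger, so the bad brackets form a semialgebraic set of positive codimension.
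\end{proof}

For $b\in B$, let $Z_b=\ker(d\varphi,\beta)\subset T_bB$. For $U\subset T_bB$, let $r(U)$ be the dimension of the restriction of $(d\beta)U$ to $Z_b$.

\begin{lemm}\label{le:base}
Let $q\geq4$ and $k\geq k_0(q)$, and let $\varphi$ be a Morse function. For generic $\beta$ we have $r(U)>\dim U$ for all $b\in B$ and all $U\subset T_bB$ with $1\leq\dim U\leq2k/3$. In particular, the isotropic subspaces of $Z_b$ have dimension less than $k/2$.
\end{lemm}

\begin{proof}
Fix the values of $d\varphi$ and $\beta$ at $b$, and a subspace $Z'\subset Z_b$ of dimension $k'=k-q-1$. If $r(U)\leq j=\dim U$, there is $Z\subset Z'$ of dimension $k'-j$ with $d\beta(U,Z)=0$. The pairs with $\dim(U\cap Z)=i$ depend on
$$j(k'-j)+i(k'-j-i)+(j-i)(k-j)$$
parameters. Each imposes $q\big(j(k'-j)-\frac12i(i+1)\big)$ conditions on $d\beta$. Since $q\geq4$ and $i\leq\min(j,k'-j)$, the difference is at least
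$$j\big(2(k'-j)-\min(j,k'-j)-q-1\big).$$
This equals $2k-3q-6$ for $j=1$. It is at least $\frac52k-6q-6$ for $2\leq j\leq k/4$, and at least $\frac k4(\frac k3-2q-2)$ for $k/4\leq j\leq2k/3$. So it exceeds $k$ when $k$ is large.

Away from the critical points of $\varphi$, take $\varphi$ as a coordinate. The bad $1$-jets of $\beta$ then form a fixed semialgebraic set of codimension greater than $k$, which a generic $\beta$ avoids by Thom's transversality theorem. At the finitely many critical points, positive codimension is enough. The last assertion follows from $r(U)\leq k-\dim U$ for isotropic $U\subset Z_b$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:exp}]
Take $k_0\geq18$ and $\beta$ as in Lemma \ref{le:base}. Apply Lemma \ref{le:fibre} with $\ell$ so large that
$$(\sigma^{-1}-1)(\ell-k)>k+q+1 .$$
Fix $x=(b,X)\in\partial B_F$. Let $Z_X\subset F$ be the common kernel of $\langle X,\cdot\rangle$ and the $J_aX$. For $U\subset F$, let $r(U)$ be the dimension of the restriction of $JU$ to $Z_X$, so that $r(U)\geq\dim JU-q-1$.

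We claim that $r(U)>j$ if $U\subset Z_X$ is isotropic of dimension $j\geq1$. For $X=0$ this is (\ref{eq:large}). For $X\neq0$, the space $\tilde U=U\oplus\setR X$ is isotropic. Therefore $J\tilde U$ vanishes on $X$, and it meets the annihilator of $Z_X$ exactly in the span of the $J_aX$. Thus $r(U)=\dim J\tilde U-q$. This exceeds $j$, by (\ref{eq:small}) if $j<\ell$ and by (\ref{eq:large}) otherwise.

Now let $U\subset\cD_x$ be isotropic and nonzero. Then $U\cap F\subset Z_X$ and $U\cap T_bB\subset Z_b$. Restricting to $Z_b\oplus Z_X\subset\cD_x$ gives, as in (\ref{eq:filt}),
\begin{align}
 \dim\omega U&\geq r(U\cap F)+r(\pr_BU),\label{eq:one}\\
 \dim\omega U&\geq r(U\cap T_bB)+r(\pr_FU).\label{eq:two}
\end{align}
If $\dim\pr_BU\leq2k/3$, then (\ref{eq:one}), the claim and Lemma \ref{le:base} give $\dim\omega U>\dim U$.

Otherwise $j=\dim\pr_FU>2k/3-k/2\geq3$. If $j\leq\ell$, then $r(\pr_FU)\geq(q-1)j-q-1>j$, and we conclude by (\ref{eq:two}). If $j>\ell$, then $i=\dim(U\cap F)>\ell-k$, and
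$$\dim\omega U\geq r(U\cap F)\geq\sigma^{-1}i-q-1>i+k\geq\dim U.\qedhere$$
\end{proof}

We now relate expansion to the equations (\ref{eq:bal}). For a bracket on a space of dimension $p$, the balanced pairs are the critical points of
$$\Phi(\gamma,\eta)=|\omega|^2_{\gamma,\eta}+2q\log\det\gamma-p\log\det\eta ,$$
where $|\omega|^2=\sum\Tr(\omega_a^T\omega_a)$ in orthonormal bases. This function is invariant under $(\gamma,\eta)\to(f\gamma,f^2\eta)$, so we always normalise $\det\eta=1$. The next lemma is an instance of the Kempf--Ness convexity argument, whose use for Einstein solvmanifolds goes back to \cite{Heb}; see also \cite{Lau}.

\begin{lemm}\label{le:KN}
If $\omega$ is expanding, then for each $\eta$ the function $\Phi(\cdot,\eta)$ has a unique critical point $\gamma(\omega,\eta)$, which is a nondegenerate minimum. Hence this point and the critical value $\psi_\omega(\eta)$ are smooth in $(\omega,\eta)$. If $\omega$ is also nonsingular, then $\psi_\omega$ has a nondegenerate minimum.
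\end{lemm}

\begin{proof}
In suitable orthonormal bases, a geodesic in the symmetric space of pairs is $\big(\mathrm{diag}(e^{ta_i}),\mathrm{diag}(e^{tb_c})\big)$, with $\sum b_c=0$. Along it,
$$\Phi=\sum\omega_c(e_i,e_j)^2e^{t(b_c-a_i-a_j)}+2qt\sum a_i+\text{const},$$
which is convex. Suppose that $\sum a_i\leq0$, and that $a_i+a_j\geq b_c$ whenever $\omega_c(e_i,e_j)\neq0$. It is enough to prove that the geodesic is constant: then $\Phi$ tends to $+\infty$ on every ray, and its Hessian is positive definite.

For the first assertion we have $b=0$. For $t>0$, the span $U_t$ of the $e_i$ with $a_i<-t$ is isotropic, and $\dim\omega U_t\leq\#\{a_j>t\}$. So the integrand in
$$\sum a_i=\int_0^\infty\big(\#\{a_j>t\}-\#\{a_i<-t\}\big)\,dt$$
is nonnegative, and it is positive unless both sets are empty. Hence $a=0$.

For the second assertion, a nonzero term in the expansion of $\det\omega_c$ gives $p\,b_c\leq2\sum a_i\leq0$ for each $c$. So $b=0$, and we are back in the first case.
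\end{proof}

\begin{rem}
A distribution of corank $2$ on $S^n$, $n\geq4$, has no balanced pair. Indeed $n$ must be odd, so $p$ is odd and $\omega_1+t\omega_2$ has a polynomial null vector $\sum t^iv_i$ with $v_0\neq0$. The span $U$ of the $v_i$ satisfies $\omega_2U\subset\omega_1U$ and $\omega_1v_0=0$, whence $\dim\omega U<\dim U$. But if $\Pi$ is the projection on $U$, then (\ref{eq:bal}) gives $q\dim U=\Tr\sum\omega_a\Pi\omega_a^T\leq q\dim\omega U$.
\end{rem}

\section{Approximate solutions in large dimension}\label{sec:app}

We first make the asymptotic condition precise, in the manner of \cite{EMM}. Let $(M,u,\theta)$ be a base. Near $\partial M$, take a local frame $(T,X_i,Z_a)$, where the $X_i$ span $\ker(du,\theta)$ and $(T,Z_a)$ is dual to $(du,\theta_a)$. Give $M$ the smooth structure in which $\sqrt u$ is a defining function. The fields
$$2uT,\qquad\sqrt u\,X_i,\qquad uZ_a$$
form a local frame of a vector bundle $\cT$, which is independent of the choices. It equals $TM$ inside and $\setR\oplus\cD\oplus\setR^q$ on the boundary. An \emph{adapted metric} is a smooth metric on $\cT$ with boundary value of the form $1\oplus\gamma\oplus\eta$. It is complete and has the form (\ref{eq:asy}), although $(\gamma,\eta)$ need not be balanced.

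The structure functions of this frame are smooth. On the boundary they are those of the solvable Lie algebra
$$[A,X]=X,\qquad[A,Z]=2Z,\qquad[X,X']=-2\omega(X,X').$$
Derivatives of smooth functions along the frame vanish on the boundary. So, by the Koszul formula, the curvature of an adapted metric and its covariant derivatives are smooth tensors on $\cT$, and the boundary value of the curvature is that of the solvable group. The tensors $du/u$ and $\nabla^2u/u$ are smooth too.

With the convention that $R(X,Y,X,Y)$ is the sectional curvature, the curvature of the group on vectors of $\cD$ is
\begin{equation}\label{eq:curv}
\begin{split}
 R(X,Y,X',Y')={}&\langle X,Y'\rangle\langle Y,X'\rangle-\langle X,X'\rangle\langle Y,Y'\rangle\\
 &-2\langle\omega(X,Y),\omega(X',Y')\rangle\\
 &-\langle\omega(X,X'),\omega(Y,Y')\rangle+\langle\omega(X,Y'),\omega(Y,X')\rangle .
\end{split}
\end{equation}
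Its Ricci tensor is block diagonal, with blocks
$$-(p+4q),\qquad-(p+2q)-2\sum\omega_a^T\omega_a,\qquad-2(p+2q)\delta_{ab}+\Tr(\omega_a^T\omega_b);$$
compare \cite[\S1]{AB}. For a balanced pair, $\Ric+\lambda g$ therefore vanishes on the boundary, where $\lambda=p+4q$.

For the rest of this section, fix a base $(B,\varphi,\beta)$ and a nonsingular expanding bracket $J$ on a space $V$ of dimension $\nu$. By Lemma \ref{le:KN}, $J$ has a balanced pair. We use it as the Euclidean structure of $V$ and of $\setR^q$, and work in orthonormal bases. Put $M_m=B_{V^m}$, and assume:
\begin{equation}\label{eq:hyp}
 \text{for all $m\geq\nu$, the Levi bracket of $\partial M_m$ is everywhere expanding.}
\end{equation}
We write $|\cdot|$ for the full tensor norm, $\|\cdot\|$ for the operator norm, $\Delta=\Tr\nabla^2$, and $(\Rr h)_{ij}=R_{iajb}h^{ab}$ for the action of the curvature on symmetric $2$-tensors.

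\begin{prop}\label{pr:app}
For large $m$ there is an adapted metric $g$ on $M_m$, whose boundary pair is a nondegenerate critical point of $\Phi$ at each point, such that
\begin{gather}
 |\Ric+\lambda g|\leq C\sqrt{mu},\label{eq:E}\\
 \|\Rr\|\leq Cm,\qquad\Rr\leq C(m\sqrt u+\sqrt m),\label{eq:R}\\
 |du|\leq Cu,\qquad|\nabla^2u|\leq C\sqrt m\,u,\qquad|\Delta u+2\nu mu|\leq Cu.\label{eq:u}
\end{gather}
The constant $C$ does not depend on $m$.
\end{prop}

The group $O(m)$ acts on $V^m=V\otimes\setR^m$ and preserves $u$ and $\theta$. Every orbit in $M_m$ meets $M_\nu$, and $M_m\subset M_{m+1}$ is the fixed set of a reflection. A family of functions or metrics, indexed by $m$, is \emph{compatible} if it is $O(m)$-invariant and commutes with restriction. For compatible metrics, $M_m$ is totally geodesic in $M_{m+1}$, with normal space the last copy of $V$.

We begin with the boundary data.

\begin{lemm}\label{le:bdry}
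There are compatible pairs $(\gamma_s,\eta_s)$ on the $\partial M_m$, smooth in $s\in[0,s_0]$, with the following properties. For large $m$, the pair $(\gamma_{1/m},\eta_{1/m})$ is a nondegenerate critical point of $\Phi$ on $\partial M_m$. Moreover $\eta_0=\mathrm{Id}$, and along $\partial M_m\subset\partial M_{m+1}$ the metric $\gamma_0$ is the Euclidean one on the last copy of $V$.
\end{lemm}

\begin{proof}
At $x\in\partial M_m$, the Levi brackets satisfy $\omega^{m+1}_x=\omega^m_x\oplus J$. By uniqueness in Lemma \ref{le:KN},
$$\gamma(\omega_x^{m+1},\eta)=\gamma(\omega_x^m,\eta)\oplus\gamma(J,\eta).$$
Compute determinants with respect to the product of a fixed metric on $B$ and the Euclidean metric. Then $\psi'_x=\psi_{\omega^m_x}-m\psi_J$ does not depend on $m$, and is $O(m)$-invariant in $x$.

The function $\psi_J$ has a nondegenerate minimum at $\mathrm{Id}$. So for small $s$ the function $\psi_J+s\psi'_x$ has a unique critical point $\eta_s(x)$ near $\mathrm{Id}$, and it is nondegenerate. The range of $s$ is uniform, since it suffices to consider $x$ in the compact manifold $\partial M_\nu$. Set $\gamma_s=\gamma(\omega_x,\eta_s(x))$. For $s=1/m$, the function $\psi_J+s\psi'_x$ is $\psi_{\omega^m_x}/m$, and the lemma follows.
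\end{proof}

View $\gamma_0^{-1}$ as a nonnegative quadratic form $\Gamma_x$ on $T_x^*(B\times V^m)$, for $x\in\partial M_m$. Its kernel is spanned by $du$ and the $\theta_a$. Identify $V^\nu$ with $\End V$, and let $\Sym_0\subset\End V$ be the trace-free symmetric endomorphisms. Every point $x\in M_m$ lifts to a boundary point in higher dimension,
$$\hat x=(x,y\,\mathrm{Id})\in\partial M_{m+\nu},\qquad y=\sqrt{u(x)/\nu}.$$
For $x$ in the interior and $\xi\in T_x^*M_m$, we define
\begin{equation}\label{eq:G}
 G(\xi,\xi)=u\min_{S\in\Sym_0}\Gamma_{\hat x}\big((\xi,S),(\xi,S)\big).
\end{equation}
If $B$ is a point, $V=\mathbb H$ and $\gamma_0$ is the round metric, this is the inverse of the quaternionic hyperbolic metric.

\begin{lemm}\label{le:adapted}
The form $G$ is the inverse of a compatible family of adapted metrics $g_0$, with boundary pair $(\gamma_0,\eta_0)$.
\end{lemm}

\begin{proof}
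Compatibility is inherited from $\Gamma$. The kernel of $\Gamma_{\hat x}$ is spanned by
\begin{equation}\label{eq:ker}
 (du,-2y\,\mathrm{Id})\quad\text{and}\quad(\theta_a,yJ_a).
\end{equation}
The endomorphisms $\mathrm{Id}$ and $J_a$ are independent and orthogonal to $\Sym_0$. So for $y>0$ the form $\Gamma_{\hat x}$ is definite on $T_x^*M_m\oplus\Sym_0$, and $G$ is smooth and positive.

Near the boundary, write $\xi=u^{-1}(\frac12z_0\,du+\sum z_a\theta_a)+u^{-1/2}\xi'$ in the coframe of $\cT$. By (\ref{eq:ker}), $G(\xi,\xi)$ is the minimum over $S$ of the value of $\Gamma_{\hat x}$ on
$$\Big(\xi',\ \nu^{-1/2}\big(z_0\,\mathrm{Id}-\sum z_aJ_a\big)+S\Big).$$
At $y=0$, the form $\Gamma_{\hat x}$ is the direct sum of $\Gamma_x$ and the Euclidean form of $\End V$. So this minimum is smooth up to $y=0$. Since $\Tr(J_a^TJ_b)=\nu\delta_{ab}$, its boundary value is $z_0^2+\sum z_a^2+\Gamma_x(\xi',\xi')$.
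\end{proof}

The next identity is the main point of the construction. It says that each new copy of $V$ adds a constant multiple of the metric to the Ricci tensor.

\begin{lemm}\label{le:key}
For the metrics $g_0$ we have, on $M_m$,
$$\Ric^{M_{m+1}}|_{TM_m}=\Ric^{M_m}-\nu g_0,\qquad\Delta^{M_{m+1}}u=\Delta^{M_m}u-2\nu u .$$
\end{lemm}

\begin{proof}
Write points as $(b,X)$ and covectors as $\xi=(\xi_B,\Xi)$, with $X,\Xi$ linear maps $\setR^m\to V$. Put $\rho=XX^T$ and $\alpha=(\xi_B,\Xi X^T)\in T_b^*B\oplus\End V$.

Consider a boundary point where $\rho$ is invertible. By Lemma \ref{le:bdry}, $\Gamma$ is the direct sum of the Euclidean form on $V\otimes\ker X$ and of a form in the remaining components of $\xi$. These components are determined by $\alpha$. Hence
$$\Gamma(\xi,\xi)=|\Xi|^2-H_{b,\rho}(\alpha,\alpha).$$
By compatibility, the form $H$ depends only on $(b,\rho)$, smoothly, and not on $m$.

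For an interior point $x$, the matrix $\hat\rho=\rho+y^2\mathrm{Id}$ attached to $\hat x$ is invertible. So
\begin{gather*}
 G(\xi,\xi)=u\big(|\Xi|^2+\mu\big),\\
 \mu(b,\hat\rho,u,\alpha)=\min_{S\in\Sym_0}\big(|S|^2-H_{b,\hat\rho}(\alpha+yS,\alpha+yS)\big).
\end{gather*}
The minimum is nondegenerate, so $\mu$ is locally a smooth function of its four arguments taken as independent variables. Let $S$ be the minimiser. Let $A$ be the $\End V$ component of $H(\alpha+yS,\cdot)$, and $A_0$ its projection on $\Sym_0$. Then $S=yA_0$ and $\partial_y\mu=-2\langle A,S\rangle$, which gives
\begin{equation}\label{eq:mu}
 \partial_u\mu=-|A_0|^2/\nu .
\end{equation}
The polarisation of (\ref{eq:G}) is $G(\xi,\xi')=u\,\Gamma_{\hat x}((\xi,S),(\xi',0))$. By (\ref{eq:ker}) we may replace $(du,0)$ by $(0,2y\,\mathrm{Id})$, and we obtain
$$G(\xi,du)=-2u^2\Tr A/\nu .$$

Let $z\in V$ be the last variable of $M_{m+1}$. Take a function $f$ on $M_m$, extend it independently of $z$, and put $\xi=df$. Then $\alpha$ does not depend on $z$, while the $\alpha$ of the covector $dz_i$ is $(0,e_iz^T)$. Therefore
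$$G(df,dz_i)=-u(Az)_i,\qquad G(dz_i,dz_j)=u\delta_{ij}+O(|z|^2).$$
At $z=0$, the Koszul formula for gradients gives
\begin{align*}
 2\nabla^2f(\nabla z_i,\nabla z_j)&=G\big(dz_i,dG(dz_j,df)\big)+G\big(dz_j,dG(dz_i,df)\big)\\
 &\qquad-G\big(df,dG(dz_i,dz_j)\big)\\
 &=-u^2(A_{ij}+A_{ji})+2u^2\delta_{ij}\Tr A/\nu .
\end{align*}
In the orthonormal basis $u^{-1/2}\nabla z_i$, the normal block of $\nabla^2f$ is thus $-uA_0$. The mixed block vanishes by symmetry. As $A_0$ is trace-free, every function $w$ which is even in $z$ satisfies, at $z=0$,
\begin{equation}\label{eq:lap}
 \Delta^{M_{m+1}}w-\Delta^{M_m}w=u\sum_i\partial_{z_i}^2w .
\end{equation}
The case $w=u$ is the second assertion.

Now take $w=|df|^2$. It depends on $z$ only through $u(x)-|z|^2$ and $\hat\rho(x)+zz^T-\nu^{-1}|z|^2\mathrm{Id}$. The second expression is harmonic in $z$. So, by (\ref{eq:mu}), the right-hand side of (\ref{eq:lap}) is
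$$-2\nu u\,\partial_u\big(u(|\Xi|^2+\mu)\big)=-2\nu|df|^2+2u^2|A_0|^2 .$$
Finally, subtract the Bochner formulas
$$\Ric(\nabla f,\nabla f)=\tfrac12\Delta|df|^2-|\nabla^2f|^2-\langle d\Delta f,df\rangle$$
of $M_{m+1}$ and $M_m$. The last terms agree by (\ref{eq:lap}). The difference is
$$-\nu|df|^2+u^2|A_0|^2-u^2|A_0|^2=-\nu|df|^2.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:app}]
Using the product metric of $B\times V^m$, extend $\gamma_s-\gamma_0$ by zero on the orthogonal complement of $\cD$. Pull it back, together with $\eta_s$, to a collar along the gradient lines of $u$. With a fixed cutoff $\chi$ equal to $1$ near $0$, put
\begin{equation}\label{eq:gs}
 g_s=g_0+\chi(u)\Big(\frac{\gamma_s-\gamma_0}u+\frac{(\eta_s-\eta_0)(\theta,\theta)}{u^2}\Big).
\end{equation}
For small $s$, these are compatible adapted metrics with boundary pair $(\gamma_s,\eta_s)$. On $M_m$ we take $g=g_{1/m}$.

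It suffices to prove the estimates at $x\in M_\nu$. There
$$T_xM_m=T_xM_\nu\oplus(V\otimes\setR^{m-\nu}),$$
and $O(m-\nu)$ fixes $x$. An invariant symmetric $2$-tensor at $x$ has norm at most $\sqrt m$ times that of its restriction to $T_xM_{\nu+1}$.

Along the totally geodesic submanifold $M_{\nu+1}$, the remaining copies of $V$ are orthogonal and are permuted by isometries. So each of them contributes the same tensor $P_s$ to the Ricci tensor of $g_s$, and $P_s$ can be computed in $M_{\nu+2}$. The constant $\lambda=\lambda_m$ increases by $\nu$ with $m$. The restriction of $\Ric+\lambda_mg_s$ to $M_{\nu+1}$ is therefore
$$\big(\Ric^{M_{\nu+1}}(g_s)+\lambda_{\nu+1}g_s\big)+(m-\nu-1)(P_s+\nu g_s).$$
The two tensors in parentheses are smooth sections of $\Sym^2\cT^*$ over the fixed compact manifold $M_{\nu+1}$, and they are smooth in $s$. The second vanishes for $s=0$, by Lemma \ref{le:key}. Hence for $s=1/m$ the sum is bounded in $C^1$, uniformly in $m$. It vanishes on the boundary, because the pair is balanced. So it is at most $C\sqrt u$, and (\ref{eq:E}) follows. The estimates (\ref{eq:u}) are obtained in the same way, since each copy of $V$ contributes $(-2\nu+O(s))u$ to $\Delta u$.

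For (\ref{eq:R}), choose a basis $(v_i)$ of $V$ such that the vectors $v_i\otimes e_\alpha$ are $g$-orthonormal at $x$. By the invariant theory of $O(m-\nu)$, the curvature tensor is a finite sum of terms in which the indices $\alpha$ are paired by Kronecker symbols. The coefficients can be read off on $M_{\nu+2}$, so they are bounded independently of $m$.

In $\langle\Rr h,h\rangle$, a Kronecker symbol either joins the two factors $h$, or produces the partial trace
$$\tau_{ij}=\sum_\alpha h(v_i\otimes e_\alpha,v_j\otimes e_\alpha),\qquad|\tau|\leq\sqrt m\,|h|.$$
The Cauchy--Schwarz inequality then gives
\begin{gather*}
 \langle\Rr h,h\rangle=\cK(\tau)+O(\sqrt m)|h|^2,\\
 \cK(\tau)=\sum R(v_i\otimes e_1,v_a\otimes e_2,v_j\otimes e_1,v_b\otimes e_2)\,\tau_{ij}\tau_{ab}.
\end{gather*}
This proves the first estimate. On the boundary, (\ref{eq:curv}) gives $\cK(\tau)=-(\Tr\tau)^2\leq0$, because different copies of $V$ commute and $\tau$ is symmetric. By smoothness on $M_{\nu+2}$, we get $\cK(\tau)\leq C\sqrt u\,|\tau|^2$, which is the second estimate.
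\end{proof}

\section{Solving the Einstein equation}\label{sec:ein}

The error (\ref{eq:E}) is small only in comparison with $\lambda$, and the dimension grows with $\lambda$. We therefore need a perturbation result whose smallness condition is free of Schauder constants. The maximum principle estimates below are elliptic versions of those used for the Ricci--DeTurck flow in \cite{Shi,Sim,SSS}. What matters here is that their leading constants are absolute when full tensor norms are used.

\begin{prop}\label{pr:pert}
There is an absolute constant $\epsilon>0$ with the following property. Let $(M,g)$ be complete and noncompact, of any dimension, with the curvature and each of its covariant derivatives bounded. Let $\lambda>0$ and $0<\kappa\leq\Lambda$ be constants, and let $r\geq0$ be a function. Let $0<v\leq1$ be a smooth function tending to $0$ at infinity, with $|dv|/v$ bounded. Suppose that
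\begin{gather*}
 \|\Rr\|\leq\Lambda,\qquad\Rr\leq r,\qquad|\nabla^2v|\leq\Lambda v,\qquad\Delta v+4rv\leq-\kappa v,\\
 |\Ric+\lambda g|\leq\epsilon\,\kappa^2\Lambda^{-1}\sqrt v .
\end{gather*}
Then there is a smooth $h$ with $|h|\leq\frac12\sqrt v$ and $\Ric(g+h)=-\lambda(g+h)$.
\end{prop}

\begin{proof}
In this proof $C$ denotes absolute constants, while $K$ may depend on all the data. Put $\cE=\Ric+\lambda g$ and $\tilde g=g+h$. Let $W$ be the DeTurck field, that is, the $\tilde g$-trace of $\nabla^{\tilde g}-\nabla^g$. Shi's formula \cite[Lemma 2.1]{Shi} states that
\begin{equation}\label{eq:shi}
 -2\big(\Ric(\tilde g)+\lambda\tilde g\big)+\mathcal L_W\tilde g=\tilde g^{ab}\nabla_a\nabla_bh+Q+P,
\end{equation}
where $P=-\tilde gY-Y\tilde g$ with $Y=\cE+\Rr(\tilde g^{-1}-g^{-1})$, and
\begin{multline*}
 Q_{ij}=\tfrac12\tilde g^{ab}\tilde g^{cd}\big(\nabla_ih_{ca}\nabla_jh_{db}+2\nabla_ah_{jc}\nabla_dh_{ib}-2\nabla_ah_{jc}\nabla_bh_{id}\\
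 -2\nabla_jh_{ca}\nabla_bh_{id}-2\nabla_ih_{ca}\nabla_bh_{jd}\big).
\end{multline*}
No factor $\nabla h$ in $Q$ is contracted with itself. So, for $|h|\leq\frac12$, the Cauchy--Schwarz inequality gives
\begin{gather*}
 |Q|\leq C|\nabla h|^2,\qquad|\nabla Q|\leq C\big(|\nabla h||\nabla^2h|+|\nabla h|^3\big),\\
 |P-2\Rr h|\leq C\big(\Lambda|h|^2+|\cE|\big).
\end{gather*}

Let $\chi$ be a compactly supported function with $0\leq\chi\leq1$ and $|d\chi|\leq1$. We first solve
\begin{equation}\label{eq:cut}
 Lh+\chi(Q+P)=0,\qquad L=(g+\chi h)^{ab}\nabla_a\nabla_b,
\end{equation}
with $h\to0$ at infinity and $|h|\leq\delta=\epsilon_1\kappa/\Lambda$. Here $\epsilon_1$ is a small absolute constant.

\emph{The linear problem.} If $|h|\leq\delta$, then $|Lv-\Delta v|\leq2\delta\Lambda v$, so
\begin{equation}\label{eq:bar}
 Lv+4rv\leq-\tfrac34\kappa v .
\end{equation}
Kato's inequality gives $L|k|\geq-|Lk|$ wherever the tensor $k$ is nonzero. Hence, if $k\to0$ at infinity and $|Lk|\leq cv$, the maximum principle gives $|k|\leq2cv/\kappa$. The same holds for Dirichlet problems on compact domains, which are therefore solvable. By exhaustion, for $h\in C^{1,\alpha}$ and $f\in C^\alpha$ with compact support, the equation $Lk=f$ has a unique solution tending to $0$. This solution is $O(v)$ in $C^{2,\alpha}$, by Schauder estimates in exponential charts. In particular, a solution of (\ref{eq:cut}) has $h$ and $\nabla h$ of order $O(v)$.

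\emph{The $C^0$ estimate.} For small $\epsilon_1$, a solution of (\ref{eq:cut}) satisfies
$$L|h|^2\geq|\nabla h|^2-(4r+\tfrac14\kappa)|h|^2-C|\cE|^2/\kappa .$$
The function $|h|^2/v$ tends to $0$ at infinity; let $A$ be its maximum. At a maximum point $L(|h|^2-Av)\leq0$. With (\ref{eq:bar}), this gives $\frac12\kappa A\leq C\epsilon^2\kappa^3/\Lambda^2$. If $\epsilon$ is small compared with $\epsilon_1$, we conclude that
\begin{equation}\label{eq:C0}
 |h|\leq\tfrac12\delta\sqrt v .
\end{equation}

\emph{The $C^1$ estimate.} We have $L|h|^2\geq|\nabla h|^2-K$. Differentiating (\ref{eq:cut}) gives
$$L|\nabla h|^2\geq|\nabla^2h|^2-C_1|\nabla h|^4-K,$$
with $C_1$ absolute and $K$ independent of $\chi$. Indeed, the terms coming from the curvature and from $d\chi$ are of lower order and are absorbed by Young's inequality. Put $a=1/(8C_1)$ and $\Psi=(a+|h|^2)|\nabla h|^2$. If $\epsilon_1^2\leq a/256$, then
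\begin{align*}
 L\Psi&\geq a|\nabla^2h|^2-16\delta|\nabla h|^2|\nabla^2h|+\tfrac34|\nabla h|^4-K(1+|\nabla h|^2)\\
 &\geq\tfrac12|\nabla h|^4-K(1+|\nabla h|^2).
\end{align*}
Evaluating at a maximum of $\Psi$ gives $|\nabla h|\leq K$ everywhere. Now $L$ has Lipschitz coefficients and $Lh$ is bounded. So $\|h\|_{C^{1,\alpha}}<K_1$, with $K_1$ independent of $\chi$.

\emph{Existence.} Let $\Omega\subset C^{1,\alpha}$ be the open set where $\sup|h|<\delta$ and $\|h\|_{C^{1,\alpha}}<K_1$. For $h\in\overline\Omega$ and $t\in[0,1]$, let $T_t(h)$ be the solution $k$, tending to $0$, of
$$(g+t\chi h)^{ab}\nabla_a\nabla_bk=-t\chi\,(Q+P)(h).$$
Since $k=O(v)$ in $C^{2,\alpha}$ uniformly, $T$ is a continuous compact homotopy, with $T_0=0$. The estimates above, applied to the cutoff $t\chi$, exclude fixed points on $\partial\Omega$. The Leray--Schauder theorem gives a solution of (\ref{eq:cut}).

Let the sets $\{\chi=1\}$ exhaust $M$. A subsequence of the solutions converges to a zero $h$ of (\ref{eq:shi}), which satisfies (\ref{eq:C0}) and has all derivatives bounded. By interpolation, its derivatives tend to $0$ at infinity, and so does $W$.

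Finally, $\Ric(\tilde g)+\lambda\tilde g=\frac12\mathcal L_W\tilde g$. The Bianchi identity for $\tilde g$ gives $\Delta W+\Ric(W)=0$, and hence
$$\tfrac12\Delta|W|^2+\tfrac12W(|W|^2)=|\nabla W|^2+\lambda|W|^2 .$$
By the maximum principle $W=0$, so $\tilde g$ is Einstein.
\end{proof}

Combining the last two propositions gives a general filling result. It requires no smallness of $\beta$.

\begin{theo}\label{th:fill}
Under the assumption (\ref{eq:hyp}), for all large $m$, the distribution $\cD$ on $\partial M_m$ and all its small deformations are boundaries at infinity of complete Einstein metrics on the interior of $M_m$.
\end{theo}

\begin{proof}
Take $g$ from Proposition \ref{pr:app}, and $r=C(m\sqrt u+\sqrt m)+1$. Choose $A$, independent of $m$, such that $8C\sqrt u\leq\nu(1+Au)$. Let $v$ be the multiple of $ue^{Au}$ whose maximum is $1$; the factor does not depend on $m$. By (\ref{eq:u}),
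$$\Delta v=-2\nu m(1+Au)v+O(1)v,\qquad|\nabla^2v|=O(\sqrt m)v .$$
So $\Delta v+4rv\leq-\frac54\nu m\,v$ for large $m$. Take $\kappa=\nu m$, and let $\Lambda$ be a large fixed multiple of $m$. Then $\kappa^2/\Lambda$ is of order $m$, whereas $|\Ric+\lambda g|=O(\sqrt m)\sqrt v$. Proposition \ref{pr:pert} applies for large $m$. It gives an Einstein metric $g+O(\sqrt u)$, which is complete and has the form (\ref{eq:asy}).

Now fix $m$, and let $\cD'=\ker\theta'$, with $\theta'$ close to $\theta$ on $M_m$. Choose an automorphism of $TM_m$, close to the identity, which carries $(du,\theta)$ to $(du,\theta')$ near the boundary. It identifies the two bundles $\cT$, and the structure functions of corresponding frames are close.

Since the balanced pair of $\cD$ is nondegenerate, $\cD'$ has a smooth balanced pair close to it. Transport $g$ by the automorphism, and correct its boundary value as in (\ref{eq:gs}). For the resulting metric $g'$, the tensors $R$, $du/u$ and $\nabla^2u/u$ on $\cT$ are $C^1$-close to those of $g$. Moreover $\Ric(g')+\lambda g'$ vanishes on the boundary, so its norm is at most $(C\sqrt m+1)\sqrt u$. The hypotheses of Proposition \ref{pr:pert} held for $g$ with room to spare, so they hold for $g'$.
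\end{proof}

\begin{proof}[Proof of Theorem \ref{th:gen}]
Extend a framed distribution on $\partial B$ to a base $(B,\varphi,\beta)$, with $\varphi$ a Morse function. Perturb $\beta$ as in Proposition \ref{pr:exp}, and fix one of the spaces $V=V_\nu$. Every large multiple $N$ of $a_q$ can be written $\nu'+m\nu$, where $\nu'$ is a multiple of $a_q$ in $[\nu,2\nu)$. For each of these finitely many $\nu'$, the base $B_{V_{\nu'}}$ satisfies (\ref{eq:hyp}), since the corresponding $M_m$ is $B_F$ with $F=V_{\nu'}\oplus V^m$. Theorem \ref{th:fill} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:ball}]
Let $O_k$ be the Stiefel manifold of $(q+1)$-frames in $\setR^k$. Up to homotopy, a framed distribution on $S^n$ is a section $x\mapsto(x,\theta_1,\dots,\theta_q)$ of $O_{n+1}\to S^n$. By \cite{Ada}, we may assume that $a_q$ divides $n+1$. Fix a multiple $k\geq\max(k_0,2q+4)$ of $a_q$, and write $n+1=k+N$.

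The Clifford bracket defines a section $c$ of $O_N$. Its intrinsic join with a map $\alpha:S^j\to O_k$ is
$$(\alpha*c)(b\cos t,X\sin t)=\big(\alpha(b)\cos t,\ c(X)\sin t\big).$$
James' generalised Freudenthal theorem \cite{Jam} states that the join with a section is an isomorphism $\pi_j(O_k)\to\pi_{j+N}(O_{k+N})$ for $j<2(k-q-1)-1$. Take $j=k-1$. Every section of $O_{n+1}$ is then homotopic to some $\alpha*c$. The projection of $\alpha$ to $S^{k-1}$ has degree one, so $\alpha$ can be chosen to be a smooth section.

The homotopy can be chosen through sections. Indeed it projects to a loop of self-maps of $S^n$ based at the identity, and such a loop is homotopic to a loop of rotations. After composing with the inverse rotations, the projected loop is contractible, and homotopy lifting applies.

Only finitely many classes $\alpha$ occur. The fibre of $O_k\to S^{k-1}$ is an iterated bundle of spheres of dimensions $k-q-1,\dots,k-2$, so its group $\pi_{k-1}$ is finite by Serre's theorem.

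For each $\alpha$, let $B$ be the unit ball of $\setR^k$, with $\varphi=1-|b|^2$ and $\beta$ an extension of $\alpha$, and apply the proof of Theorem \ref{th:gen}. For all large $N$, it gives the required Einstein metrics on the ellipsoid $B_F\simeq B^{n+1}$. Deform linearly the norm of $F$ to the standard one, $J$ to $c$, and $\beta$ to the extension of $\alpha$ which is homogeneous of degree one. The forms $du,\theta_1,\dots,\theta_q$ of (\ref{eq:thick}) remain independent on the boundary. So the distribution is homotopic to $\alpha*c$.
\end{proof}

\end{document}
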